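\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\one}{\langle 1\rangle}

\title[The level of local rings]{On the level of local rings in which $2$ is not a unit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Baeza, the level of a local ring is infinite or of the form $2^n$ or $2^n-1$. We show that every number $2^n-1$ occurs. For $n\geq 2$ the examples are normal local domains with arbitrary residue field of characteristic $2$, over which the Pfister form $2^n\one$ is isotropic but non-zero in the Witt ring.
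\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The \emph{level} $s(R)$ of a commutative ring $R$ is the least number of squares with sum $-1$, and is $\infty$ if there is no such sum. Pfister \cite{Pfister} proved that the finite levels of fields are exactly the powers of $2$, whereas Dai, Lam and Peng \cite{DLP} proved that every positive integer is the level of a domain. For a semilocal ring $R$ of finite level, Baeza \cite{Baeza75}, \cite{Baeza78} obtained the following restrictions.
\begin{enumerate}
\item\label{item:B1} The level of $R$ is of the form $2^n$ or $2^n-1$.
\item\label{item:B2} If $2$ is a unit in $R$, then the level of $R$ is a power of $2$.
\end{enumerate}
The ring $\Z/4$ has level $3$. To our knowledge, it has remained open whether any of the numbers $7,15,31,\dots$ is the level of a local or semilocal ring. We show in Theorem \ref{thm:main} that all of them are. This completes the determination of the levels of local rings; see Corollary \ref{cor:levels}.

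\begin{remark}\label{rmk:hensel}
Such examples cannot be found by $2$-adic computations. In a henselian local ring of residue characteristic $2$, the polynomial $t^2+t+2$ has a root $\theta$, and
$$-1=(2\theta+1)^2+2^2+1^2+1^2.$$
So the level is at most $4$. On the other hand, by (\ref{item:B2}), the level drops to a power of $2$ on every local ring in which $2$ is invertible. Our argument has to use an ordering and the prime $2$ at the same time.
\end{remark}
\vspace{1ex}

\noindent
{\bf Statement of results}.
We write $r\one$ for the module $R^r$ with the symmetric bilinear form $v\cdot w=\sum v_iw_i$, and we put $q(v)=v\cdot v$. The Witt ring of non-degenerate symmetric bilinear forms over $R$ is denoted by $W(R)$; see \cite{MH}. For a local ring $(R,\m,k)$, a bar denotes reduction modulo $\m$. We call $v\in R^r$ \emph{constant modulo $\m$} if all coordinates of $\bar v$ are equal.

Section \ref{sec:moving} uses an idea from the proof of the Chain Lemma by Rogers and Schlichting \cite{RS}. They move a vector until its components in an orthogonal decomposition have unit length \cite[Lemmas 2.5 and 3.4]{RS}. This can be tested over the residue field, where $q$ is additive if the characteristic is $2$, and the vectors that resist their moves are sums $u_1+\cdots+u_r$ of orthonormal vectors \cite[proof of Theorem 2.10]{RS}. Applied to isotropic vectors, the same idea gives our first result.

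\begin{theorem}[Non-constant isotropic vectors]\label{thm:nonconstant}
Let $(R,\m,k)$ be a local ring with $\operatorname{char}k=2$, and let $n\geq 1$. Assume that there is a vector $v\in R^{2^n}$ with $q(v)=0$ which is not constant modulo $\m$. Then $s(R)\leq 2^{n-1}$, and $2^n\one=0$ in $W(R)$.
\end{theorem}

This is a form of Baeza's restriction (\ref{item:B1}) which locates the possible exception, and it belongs to the theory of round forms of Knebusch \cite{Knebusch} and Baeza \cite{Baeza78}. We claim no novelty for its numerical consequences. Since we need it for all residue fields, including $\F_2$, we prove it in Section \ref{sec:moving}.
\vspace{1ex}

Theorem \ref{thm:nonconstant} leaves one place to look for a local ring of level $2^n-1$, namely the point $(1,\dots,1)$ modulo $2$. Let $A$ be a discrete valuation ring with maximal ideal $2A$ whose fraction field is formally real, for instance $A=\Z_{(2)}$. For $N=2^n$, put
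\begin{equation}\label{eqn:Rn}
R_n=\Bigl(A[t_1,\dots,t_{N-1}]\big/(1+t_1^2+\cdots+t_{N-1}^2)\Bigr)_{(2,\;t_1-1,\;\dots,\;t_{N-1}-1)}.
\end{equation}
Our main result says that the exception is real.

\begin{theorem}[Local rings of level $2^n-1$]\label{thm:main}
For every $n\geq 2$, the local ring $R_n$ has the following properties.
\begin{enumerate}
\item\label{main:witt} The element $\one$ of $W(R_n)$ has additive order $2^{n+1}$. In particular, the isotropic Pfister form $2^n\one$ is non-zero in $W(R_n)$.
\item\label{main:level} The level of $R_n$ is $2^n-1$.
\end{enumerate}
\end{theorem}

For $n=2$ and $A=\Z_{(2)}$, this can be seen in the quotient $\Z/4$ of $R_2$. For $n\geq 3$, no artinian quotient detects the level, by Remark \ref{rmk:hensel}.

The proof is in Section \ref{sec:witt}. It compares two facts about cycles of middle dimension on the quadric $q=0$. After adjoining $\sqrt{-1}$, the quadric has a model whose special fibre has a single singular point, and this point lies over $(1:\dots:1)$. Cycles that stay away from it are multiples of a linear section. However, if $2^n\one$ vanished in $W(R_n)$, then some multiple of a class of odd degree would stay away from it. The first fact is an algebraic version of the orthogonality of such cycles to the vanishing cycle of a node. The class of odd degree comes from Rost's correspondence on a Pfister quadric \cite{Rost}, \cite{EKM}.

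\begin{corollary}\label{cor:levels}
A positive integer is the level of a local ring if and only if it is of the form $2^n$ or $2^n-1$. Moreover, for every field $k$ of characteristic $2$ and every $n\geq 2$, there is a normal noetherian local domain with residue field $k$ and level $2^n-1$.
\end{corollary}

By (\ref{item:B1}), the same integers are the finite levels of semilocal rings. The corollary is proved in Section \ref{sec:examples}.

\section{The Moving Lemma}\label{sec:moving}

In this section, $(R,\m,k)$ is a local ring with $\operatorname{char}k=2$. For $v\in R^r$ and $I\subset\{1,\dots,r\}$, we put
$$q_I(v)=\sum_{i\in I}v_i^2\in R,\qquad \sigma_I(v)=\sum_{i\in I}\bar v_i\in k.$$
The reduction of $q_I(v)$ is $\sigma_I(v)^2$. Hence $q_I(v)$ is a unit if and only if $\sigma_I(v)\neq 0$. We write $e_I$ for the vector with coordinates $1$ on $I$ and $0$ elsewhere, and we put $c=(1,\dots,1)$.

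Our first goal is to give the components of a vector unit length. Over $\F_2$ a unit is never a sum of two units, so we allow three components. When $2$ is invertible, reflections are used for the same purpose in \cite[\S 2]{GSZ}.

\begin{lemma}[Moving Lemma]\label{lem:moving}
Let $r=4t$ with $t\geq 2$ even, and partition $\{1,\dots,r\}$ into sets $I_1,I_2,I_3$ of sizes $2t,t,t$. Let $v\in R^r$ with $q(v)\in R^*$. Then there is an isometry $g$ of $r\one$ such that the elements $a_j=q_{I_j}(gv)$ satisfy one of the following conditions.
\begin{enumerate}
\item\label{mov:two} The elements $a_1$ and $a_2+a_3$ are units.
\item\label{mov:three} The elements $a_1$, $a_2$ and $a_3$ are units.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma\neq0$ be the sum of all coordinates of $\bar v$. If there is a set $I$ of size $2t$ with $\sigma_I(v)\notin\{0,\sigma\}$, then a permutation of the coordinates gives (\ref{mov:two}).

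Assume that there is no such set. Given $i\neq j$, compare a set of size $2t$ which contains $i$ but not $j$ with the set obtained by exchanging $i$ for $j$. Since $\{0,\sigma\}$ is a subgroup of $k$, we find $\bar v_i-\bar v_j\in\{0,\sigma\}$. Therefore
$$\bar v=\lambda c+\sigma e_S$$
for some $\lambda\in k$ and some set $S$. For every set $I$ of even size, we have $\sigma_I(v)=|S\cap I|\,\sigma$. In particular, $|S|$ is odd.

If $3\leq |S|\leq r-3$, then $|S|=s_1+s_2+s_3$ for odd positive integers $s_1\leq 2t-1$ and $s_2,s_3\leq t-1$. After a permutation we have $|S\cap I_j|=s_j$, and (\ref{mov:three}) holds.

There remain the cases $|S|=1$ and $|S|=r-1$. Replacing $\lambda$ by $\lambda+\sigma$ replaces $S$ by its complement, so we may assume $|S|=1$. Choose a set $J\supset S$ of size $6$. As $q(e_J)=6$ and $3\in R^*$, the reflection
$$\tau(w)=w-\tfrac13(e_J\cdot w)\,e_J$$
is an isometry of $r\one$. The reduction of $\tau(v)$ is $\lambda c+\sigma e_{J\setminus S}$. Since $|J\setminus S|=5\leq r-3$, the previous case applies to $\tau(v)$.
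\end{proof}

Let $V$ be a free $R$-module of finite rank with a non-degenerate symmetric bilinear form. We call $b\in R$ a \emph{multiplier} of $V$ if there is an endomorphism $f$ of $V$ with $f^*f=ff^*=b$, where $f^*$ is the adjoint. A unit $a$ is a multiplier if and only if $\langle a\rangle\otimes V\cong V$. Thus the unit multipliers form a group. The following is a version of Pfister's doubling formula.

\begin{lemma}\label{lem:doubling}
Let $a,b$ be multipliers of $V$ with $a\in R^*$. Then $a+b$ is a multiplier of $V\perp V$.
\end{lemma}

\begin{proof}
We may replace $V\perp V$ by the isometric space $V\perp(\langle a\rangle\otimes V)$. Choose $f$ with $f^*f=ff^*=b$. The endomorphism
$$g(x,y)=(fx-ay,\;x+f^*y)$$
has adjoint $g^*(x,y)=(f^*x+ay,\;-x+fy)$, and both composites are multiplication by $a+b$.
\end{proof}

\begin{proposition}\label{prop:round}
Let $r$ be a power of $2$. Every unit of $R$ which is a sum of $r$ squares is a multiplier of $r\one$.
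\end{proposition}

\begin{proof}
Let $a=q(v)$ be a unit with $v\in R^r$. For $r=1,2,4$, identify $R^r$ with $R$, with $R\otimes\Z[i]$, or with the quaternions over $R$, and use left multiplication by $v$. Its adjoint is left multiplication by the conjugate of $v$.

For $r=4t\geq 8$, we use induction. Write $a=a_1+a_2+a_3$ as in Lemma \ref{lem:moving}. By induction, the unit $a_1$ is a multiplier of $2t\one$. We claim that $a_2+a_3$ is also a multiplier of $2t\one$. In case (\ref{mov:two}), this is the induction hypothesis. In case (\ref{mov:three}), the units $a_2$ and $a_3$ are multipliers of $t\one$, and the claim follows from Lemma \ref{lem:doubling}. Another application of that lemma shows that $a$ is a multiplier of $r\one$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonconstant}]
Put $m=2^{n-1}$. If $\sigma_I(v)$ vanished for all sets $I$ of size $m$, then exchanging one index would show that all $\bar v_i$ are equal. So there is such a set for which $a=q_I(v)$ is a unit. The sum of the other $m$ squares is $-a$. By Proposition \ref{prop:round}, both $a$ and $-a$ are multipliers of $m\one$, and hence so is $-1$. This means that
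$$m\one\cong m\langle -1\rangle.$$
Thus $m\one$ represents $-1$, and $2m\one\cong m\langle 1,-1\rangle$ is zero in $W(R)$.
\end{proof}

\section{The order of $\one$ in $W(R_n)$}\label{sec:witt}

Fix $n\geq2$, and write $N=2^n=2m$. Note that $m$ is even. Let $A$ be as in the introduction, with residue field $k$ and formally real fraction field $F$. Put
$$B=A[i],\qquad L=F(i),\qquad \pi=1+i,\qquad\text{where } i^2=-1.$$
Since $\pi$ is a root of the Eisenstein polynomial $t^2-2t+2$, the ring $B$ is a discrete valuation ring with uniformiser $\pi$, residue field $k$ and fraction field $L$.

Let $X\subset\PP^{N-1}_A$ be the hypersurface $T_0^2+\cdots+T_{N-1}^2=0$. It is flat over $A$, and its generic fibre $Q$ is a smooth quadric of dimension $2m-2$. In particular, $X$ is integral. The ring $R_n$ is the local ring of $X$ at the point
$$x=(1:\dots:1)\in X(k).$$
There is a unique point of $X_B$ above $x$, which we also denote by $x$.

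The quadric $Q_L$ is split. We use the following standard description of its Chow ring, in which $h$ denotes the hyperplane class; see \cite[\S\S 64 and 68]{EKM}.
\begin{itemize}
\item[(a)] For $0\leq j\leq m-2$, we have $\CH^j(Q_L)=\Z\,h^j$.
\item[(b)] We have $\CH^{m-1}(Q_L)=\Z\,l\oplus\Z\,l'$ and $l+l'=h^{m-1}$. Here $l$ and $l'$ are the classes of the two families of linear subspaces of dimension $m-1$. Two such subspaces which meet in dimension $m-2$ lie in different families. Since $m$ is even, $l^2=l'^2=0$ and $\deg(l\,l')=1$.
\item[(c)] For every smooth $L$-variety $Y$, the external product gives an isomorphism $\CH^*(Y)\otimes\CH^*(Q_L)\cong\CH^*(Y\times Q_L)$. The ring $\CH^*(Q_L)$ does not change under extensions of $L$.
\end{itemize}
For $z\in\CH^{m-1}(Q_L)$, we put $d(z)=\deg(z\,h^{m-1})$. Thus $d(l)=d(l')=1$ and $d(h^{m-1})=2$.

Our first goal is to describe the cycles that stay away from $x$. This is where the residue characteristic enters.

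\begin{lemma}\label{lem:node}
Let $Z\subset Q_L$ be a closed subvariety of dimension $m-1$ whose closure in $X_B$ does not contain $x$. Then $[Z]\in\Z\,h^{m-1}$.
\end{lemma}

\begin{proof}
Let $\varepsilon_1$ and $\varepsilon_2$ be the first two elementary symmetric polynomials in the $T_j$, so that $\sum T_j^2=\varepsilon_1^2-2\varepsilon_2$. Introduce a further homogeneous coordinate $w$, and define $X'\subset\PP^N_B$ by the equations
$$\varepsilon_1=\pi w,\qquad \varepsilon_2=i\,w^2.$$
As $\pi^2=2i$, forgetting $w$ defines a morphism $\nu:X'\to X_B$, which is an isomorphism on generic fibres. We identify the generic fibre of $X'$ with $Q_L$.

The first equation defines a linear subspace $\PP^{N-1}_B$, and $X'$ is a quadric in this subspace. Its special fibre is given by the quadratic form $\varepsilon_2+w^2$ on $E\oplus k$, where $E=\{\varepsilon_1=0\}\subset k^N$. This form is non-zero, so $X'$ is flat over $B$. The polar form of $\varepsilon_2$ is
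$$(u,u')\longmapsto\varepsilon_1(u)\varepsilon_1(u')-u\cdot u'.$$
On $E$ it is the dot product, whose radical is the line spanned by $c=(1,\dots,1)$. The polar form of $w^2$ is zero. Finally, $\varepsilon_2(c)=m(2m-1)=0$ in $k$. It follows that the only singular point of the geometric special fibre is $y=(c:0)$. Hence $X'\setminus\{y\}$ is smooth over $B$, and therefore regular.

Let $Z'$ be the closure of $Z$ in $X'$. Since $\nu(y)=x$, the hypothesis implies $y\notin Z'$. Thus $X'$ is regular at every point of $Z'$, and all stalks of $\OO_{Z'}$ have projective dimension at most $\dim X'$. As $X'$ is projective over $B$, the sheaf $\OO_{Z'}$ has a finite resolution $\E_\bullet$ by vector bundles on $X'$.

Consider the two linear embeddings $\Lambda_\pm:\PP^{m-1}_B\to X'$ given by
\begin{gather*}
(T_0,\dots,T_{N-1})=(u_1,\pm iu_1,\,u_2,iu_2,\,\dots,\,u_m,iu_m),\\
w=\delta_\pm u_1+u_2+\cdots+u_m,\qquad\text{where }\delta_+=1,\ \delta_-=-i.
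\end{gather*}
These satisfy $\varepsilon_1=\pi w$ because $1-i=-i\pi$. They satisfy $\varepsilon_2=iw^2$ because $\sum T_j^2=0$ and $2$ is not a zero divisor in $B$. Their generic fibres meet in dimension $m-2$, so they represent $l$ and $l'$ in some order. On the other hand, $\Lambda_+$ and $\Lambda_-$ agree modulo $\pi$, since $i\equiv-i\equiv1$.

A vector bundle on $\PP^{m-1}_B$ has the same Euler characteristic on both fibres. Consequently, the integer
$$\chi_\pm=\sum_p(-1)^p\,\chi\bigl(\PP^{m-1}_L,\;\Lambda_\pm^*\E_p\bigr)$$
can be computed on the special fibre, and $\chi_+=\chi_-$. Now $\chi_\pm$ is the Euler characteristic of the product in $K_0(Q_L)$ of the structure sheaves of $Z$ and of the generic fibre of $\Lambda_\pm$. These two subvarieties have complementary dimensions. The Chern character of the structure sheaf of a subvariety is its cycle class plus terms of higher codimension. So, by Riemann--Roch \cite[\S 15.2]{Fulton}, $\chi_\pm$ is their intersection number.

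We conclude that $\deg([Z]\,l)=\deg([Z]\,l')$. Writing $[Z]=al+bl'$ and using (b), we obtain $a=b$. Thus $[Z]=a\,h^{m-1}$.
\end{proof}

\begin{corollary}\label{cor:torsion}
Let $\U\subset X$ be an open neighbourhood of $x$, and put $U=\U\cap Q$. If the restriction of $\mu\in\CH^{m-1}(Q_L)$ to $U_L$ is torsion, then $d(\mu)$ is even.
\end{corollary}

\begin{proof}
By the localisation sequence, a non-zero multiple of $\mu$ is a linear combination of classes of subvarieties of $Q_L\setminus U_L$. Their closures lie in $X_B\setminus\U_B$, so their classes lie in $\Z\,h^{m-1}$, by Lemma \ref{lem:node}. By (b), the quotient $\CH^{m-1}(Q_L)/\Z\,h^{m-1}$ is torsion-free. Hence $\mu\in\Z\,h^{m-1}$, and $d(\mu)$ is even.
\end{proof}

Next we use that $F$ is formally real. For $\rho\in\CH^{m-1}(Q\times Q)$, properties (a) and (c) give a unique expression
\begin{equation}\label{eqn:kunneth}
\rho_L=1\times\lambda+\sum_{j=1}^{m-2}c_j\,h^j\times h^{m-1-j}+\mu\times1
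\end{equation}
with $c_j\in\Z$ and $\lambda,\mu\in\CH^{m-1}(Q_L)$. The following parity argument is familiar from the construction of Rost's correspondence.

\begin{lemma}\label{lem:parity}
In (\ref{eqn:kunneth}), we have $d(\lambda)\equiv d(\mu)\pmod 2$.
\end{lemma}

\begin{proof}
Extensions of $F$ of odd degree are formally real. Therefore all closed points of $Q$ have even degree. Let $\Delta:Q\to Q\times Q$ be the diagonal. Then the class $\Delta^*(\rho)\,h^{m-1}\in\CH_0(Q)$ has even degree. Computed over $L$, this degree is $d(\lambda)+2\sum c_j+d(\mu)$.
\end{proof}

We can now prove the central statement. Write $\HH$ for the hyperbolic plane.

\begin{proposition}\label{prop:nonzero}
The class of $N\one$ in $W(R_n)$ is non-zero.
\end{proposition}

\begin{proof}
Assume that it is zero. Then $N\one\perp M\cong M'$ for metabolic spaces $M$ and $M'$ over $R_n$. Their Lagrangians are free because $R_n$ is local. Over a ring containing $\frac12$, a metabolic space with a free Lagrangian is an orthogonal sum of hyperbolic planes. Hence, for some $e\geq0$, there is an isometry
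\begin{equation}\label{eqn:stable}
\HH^{m+e}\cong N\one\perp\HH^e\qquad\text{over }R_n[\tfrac12].
\end{equation}

Let $I$ be the affine $F$-scheme of isometries from $\HH^{m+e}$ to $N\one\perp\HH^e$. Since $N\one$ is hyperbolic over $L$, the scheme $I_L$ is isomorphic to the split orthogonal group $O_{N+2e}$. In particular, $I$ is smooth, and each connected component of $I_L$ is isomorphic as a variety to the split group $SO_{N+2e}$.

The entries of the matrix of (\ref{eqn:stable}) are regular functions on $U=\U\cap Q$ for some open neighbourhood $\U\subset X$ of $x$. They define a morphism $\gamma:U\to I$. The variety $U$ is geometrically irreducible. Let $I^0$ be the component of $I$ which contains the image of $U$, and let $G\subset I^0_L$ be the component which contains the image of $U_L$.

Over the function field $F(I^0)$, the form $N\one\perp\HH^e$ is hyperbolic. By Witt cancellation, so is $N\one$. Therefore $Q_{F(I^0)}$ contains a linear subspace of dimension $m-1$. Its closure defines a class
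$$\beta\in\CH^{m-1}(I^0\times Q).$$
By (a) and (c), the pull-back of $\beta$ to $G\times Q_L$ has the form
\begin{equation}\label{eqn:beta}
1\times\lambda_0+\sum_{j=1}^{m-1}\alpha_j\times h^{m-1-j}
\end{equation}
with $\lambda_0\in\CH^{m-1}(Q_L)$ and $\alpha_j\in\CH^j(G)$. Restriction to the generic point of $G$ shows that $\lambda_0$ is the class of a linear subspace. Thus $d(\lambda_0)=1$.

The groups $\CH^j(G)$ are torsion for $j>0$. Indeed, by a theorem of Grothendieck \cite{Grothendieck}, the Chow ring of a split semisimple group is the quotient of the Chow ring of its flag variety by the ideal generated by the first Chern classes of the characters, and these classes generate the latter ring rationally. As $m\geq2$, the class $\alpha_{m-1}$ is torsion.

Restriction from $Q\times Q$ to $U\times Q$ is surjective on Chow groups. Choose $\rho\in\CH^{m-1}(Q\times Q)$ which restricts to $(\gamma\times\mathrm{id})^*\beta$, and write $\rho_L$ as in (\ref{eqn:kunneth}). On $U_L\times Q_L$, compare this expression with the pull-back of (\ref{eqn:beta}). By (c), we obtain
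$$\lambda=\lambda_0\qquad\text{and}\qquad\mu|_{U_L}=\gamma_L^*\,\alpha_{m-1}.$$
The first equality and Lemma \ref{lem:parity} show that $d(\mu)$ is odd. The second equality and Corollary \ref{cor:torsion} show that $d(\mu)$ is even. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The vector $v=(1,t_1,\dots,t_{N-1})$ over $R_n$ is unimodular and isotropic. After appending $N$ zeros, it is not constant modulo the maximal ideal. Theorem \ref{thm:nonconstant} therefore gives $2N\one=0$ in $W(R_n)$. Together with Proposition \ref{prop:nonzero}, this proves (\ref{main:witt}).

By construction, $s(R_n)\leq N-1$. Suppose that $-1=y_1^2+\cdots+y_{N-2}^2$ in $R_n$. Then
$$(1,y_1,\dots,y_{N-2},0)\in R_n^N$$
is isotropic and is not constant modulo the maximal ideal. By Theorem \ref{thm:nonconstant}, we have $N\one=0$ in $W(R_n)$, contrary to Proposition \ref{prop:nonzero}. This proves (\ref{main:level}).
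\end{proof}

\section{Examples with prescribed residue field}\label{sec:examples}

We first show that our hypothesis on $A$ does not restrict its residue field.

\begin{lemma}\label{lem:dvr}
For every field $k$ of characteristic $2$, there is a discrete valuation ring $A$ with maximal ideal $2A$, residue field $k$ and formally real fraction field.
\end{lemma}

\begin{proof}
Write $k$ as the union of a well-ordered tower which starts at $\F_2$, has simple extensions as its successor steps, and has unions at its limit steps. Starting with $\Z_{(2)}$, we construct a corresponding tower of discrete valuation rings with uniformiser $2$ and compatibly ordered fraction fields. Let $A$ be the ring at some stage, with ordered fraction field $F$.

For a transcendental step, take $A[t]_{(2)}$ and extend the ordering to $F(t)$. For an algebraic step, lift the minimal polynomial of a generator to a monic polynomial $P\in A[t]$. After subtracting the constant $2(P(0)^2+1)$, we may assume $P(0)<0$. The ring $A[t]/(P)$ is a discrete valuation ring with uniformiser $2$ and the required residue field. The polynomial $P$ has a root in the real closure of $F$, so the ordering extends to $F[t]/(P)$.

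At a limit step, and at the end, take the union. Each of its non-zero elements is a unit times a power of $2$, so it is again a discrete valuation ring with uniformiser $2$.
\end{proof}

\begin{proposition}\label{prop:properties}
For $n\geq 2$, the ring $R_n$ is a normal noetherian local domain of dimension $2^n-1$ with the same residue field as $A$. For every non-maximal prime ideal $\p$ of $R_n$, the localisation $(R_n)_\p$ has level $2^{n-1}$.
\end{proposition}

\begin{proof}
We keep the notation of Section \ref{sec:witt}. The integral scheme $X$ is a hypersurface in a regular scheme, so it is Cohen--Macaulay. Its generic fibre is smooth. Its equation is $\varepsilon_1^2=2\varepsilon_2$, and its special fibre has a single generic point, defined by $2=\varepsilon_1=0$. At this point $\varepsilon_2$ does not vanish, as one sees by evaluating at $(1,1,0,\dots,0)$. So the maximal ideal there is generated by a local equation for $\varepsilon_1$. By Serre's criterion, $X$ is normal. The dimension and the residue field of $R_n$ can be read off from (\ref{eqn:Rn}).

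Let $\p$ be a non-maximal prime. If $2\in\p$, then some $t_j-1$ is not in $\p$. Thus $(1,t_1,\dots,t_{N-1})$ is not constant modulo $\p$, and the level of $(R_n)_\p$ is at most $m$, by Theorem \ref{thm:nonconstant}. If $2\notin\p$, the same bound follows from Baeza's result (\ref{item:B2}) quoted in the introduction. Finally, $(R_n)_\p$ is contained in $F(Q)$, which has level $m$ by Pfister's theorem; see \cite{Pfister} or \cite[Chapter XI, \S 2]{Lam}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:levels}]
Let $R$ be a local ring of finite level $s$. If $2$ is a unit, then $s$ is a power of $2$, by Baeza's result (\ref{item:B2}). Otherwise, choose $n$ with $2^{n-1}\leq s\leq 2^n-1$. If $s\neq2^n-1$, there is an isotropic vector in $R^{2^n}$ with one coordinate $1$ and another coordinate $0$. Then $s=2^{n-1}$, by Theorem \ref{thm:nonconstant}.

Conversely, every power of $2$ is the level of a field \cite{Pfister}. The numbers $2^n-1$ with $n\geq2$ are realised, with all the stated properties, by Theorem \ref{thm:main}, Lemma \ref{lem:dvr} and Proposition \ref{prop:properties}.
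\end{proof}

\begin{example}
The local ring
$$\Bigl(\Z[t_1,\dots,t_7]\big/(1+t_1^2+\cdots+t_7^2)\Bigr)_{(2,\;t_1-1,\;\dots,\;t_7-1)}$$
has level $7$, and $\one$ has order $16$ in its Witt ring. Its localisations at non-maximal primes have level $4$, by Proposition \ref{prop:properties}. Its henselisation, its completion and its artinian quotients have level at most $4$, by Remark \ref{rmk:hensel}.
\end{example}

\end{document}
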